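\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Double points and $\Phi^4$ fields]{Double points of L\'evy processes and the existence of $\Phi^4$ fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81T08, 60G51, 60G60, 82B20}
\keywords{Double points, L\'evy process, $\Phi^4$ measure, triviality, lace expansion}

\begin{document}

\begin{abstract}
We construct a non-Gaussian $\Phi^4$ field for every symmetric L\'evy exponent $\Psi$ that satisfies the integral test $\int(1+\Psi)^{-2}<\infty$ for double points. For exponents obtained by stable subordination we prove the converse at weak coupling, together with Landau's formula for the renormalized coupling constant. At the critical order $\Psi(p)\asymp|p|^{d/2}\log^a|p|$, the transition between Gaussian and non-Gaussian limits occurs at $a=1/2$. Earlier constructions required an order strictly greater than $d/2$.
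\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{sec1}

The connection between the $\Phi^4$ field and the intersections of Brownian paths goes back to Symanzik \cite{Sy}. It suggests that the quartic interaction survives in the continuum exactly when the paths have double points. For Brownian motion this is now known. Non-Gaussian fields exist in dimensions $d\le3$, see \cite{BFS2,GJ,GH}, and the continuum limits are Gaussian for $d\ge4$ by the work of Aizenman \cite{A}, Fr\"ohlich \cite{F}, and Aizenman and Duminil-Copin \cite{AD}. For the fractional Laplacian of order $\alpha$, Duch, Gubinelli and Rinaldi \cite{DGR} constructed the field for all $\alpha>d/2$ (see also \cite{EW}), and Panis \cite{Pa} proved triviality for reflection positive models with $\alpha\le d/2$. These results locate the threshold on the scale of powers. They do not decide whether power counting or the existence of double points is the true criterion. In this paper we study that question for general L\'evy processes, where the two differ.

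Let $X$ be a symmetric L\'evy process in $\RR^d$ with $\EE e^{ip\cdot X(t)}=e^{-t\Psi(p)}$, and put
$$
B(\mu)=\int_{\RR^d}\frac{1}{(\mu+\Psi(p))^2}\,\frac{dp}{(2\pi)^d},\qquad \mu>0 .
$$
This function is finite everywhere or infinite everywhere. If $e^{-t\Psi}$ is integrable for all $t>0$, then $X$ has double points if and only if $B<\infty$; see \cite{FS,LRS}, and \cite[Section 4]{LX} for this form of the criterion.

We define the field through lattice approximations. A {\it lattice exponent} on $\eps\ZZ^d$ is a function $\sum_{x\in\eps\ZZ^d}J(x)(1-\cos p\cdot x)$ with $J\ge0$ symmetric and summable. An example is the symbol $\Delta_\eps(p)=2\eps^{-2}\sum_j(1-\cos\eps p_j)$ of the discrete Laplacian. Let $\Lambda_n=\eps_n\ZZ^d/L_n\ZZ^d$ be discrete tori with $\eps_n\to0$ and $L_n\to\infty$, and let $\Lambda_n^*\subset(-\pi/\eps_n,\pi/\eps_n]^d$ be their dual groups. A {\it discretization} of $\Psi$ is a sequence of lattice exponents $\Psi_n$ on $\eps_n\ZZ^d$ such that $\Psi_n\to\Psi$ locally uniformly and
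$$
B_n(\mu):=L_n^{-d}\sum_{p\in\Lambda_n^*}(\mu+\Psi_n(p))^{-2}\longrightarrow B(\mu)\quad\text{for all }\mu>0 .
$$
Every $\Psi$ has a discretization (Lemma~\ref{lem:disc}). Given $\lambda_n>0$, we consider the probability measure on $\RR^{\Lambda_n}$ with density proportional to
\begin{equation}\label{eq:measure}
\exp\Big\{-\eps_n^d\sum_{x\in\Lambda_n}\Big(\frac12\phi_x(\Psi_n\phi)_x+\frac{\nu_n}2\phi_x^2+\frac{\lambda_n}{24}\phi_x^4\Big)\Big\},
\end{equation}
where $\Psi_n$ acts as a Fourier multiplier. We fix a mass $m>0$, and always determine the counterterm $\nu_n\in\RR$ by the condition $\eps_n^d\sum_x\la\phi_0\phi_x\ra=m^{-2}$. We identify $\Lambda_n$ with $\eps_n\ZZ^d\cap[-L_n/2,L_n/2)^d$ and regard $\phi$ as the distribution $\phi(f)=\eps_n^d\sum_xf(x)\phi_x$. The resulting laws on $\mathcal S'(\RR^d)$ are tight (Lemma~\ref{lem:tight}), and we call their limit points {\it continuum limits}.

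Our first theorem shows that the integral test for double points is sufficient for the existence of an interacting field. We write $c_j(f)$ for the $j$th cumulant of $\phi(f)$, and $G$ for the operator $(m^2+\Psi)^{-1}$.

\begin{theorem}\label{th:exist}
There are absolute constants $\kappa_0,C>0$ with the following property. Let $\Psi$ be a symmetric L\'evy exponent with $B<\infty$, take any discretization of $\Psi$, and let $\lambda_n=\lambda$ with $\kappa:=\lambda B(m^2)\le\kappa_0$. Then every continuum limit is stationary and non-Gaussian. Moreover, for all $f\in C_c^\infty(\RR^d)$,
\begin{align}
|c_2(f)-(f,Gf)|&\le C\kappa^2(f,Gf),\label{eq:c2}\\
\big|c_4(f)+\lambda\|Gf\|_4^4\big|&\le C\kappa\,\lambda m^{-8}\|f\|_4^4.\label{eq:c4}
\end{align}
\end{theorem}

For any given $\lambda$, the condition $\kappa\le\kappa_0$ holds for all large $m$. No scaling, isotropy, reflection positivity or regularity of the L\'evy measure is assumed. For instance, the theorem covers $\Psi(p)=\sum_j|p_j|^{\alpha_j}$ with $0<\alpha_j\le2$ and $\sum_j1/\alpha_j<2$. The constructions in \cite{DGR,EW,GH} concern powers of the Laplacian. They give information, such as quartic tail bounds, that we do not pursue, but they need the coupling to decay like a positive power of the length scale. Theorem~\ref{th:exist} applies when there is no such power.

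Our second theorem goes in the opposite direction. Let $U_4$ be the fourth joint cumulant under \eqref{eq:measure}. The {\it renormalized coupling constant} is
$$
g_n=-m^8\eps_n^{3d}\sum_{x,y,z\in\Lambda_n}U_4(0,x,y,z).
$$

\begin{theorem}\label{th:triv}
For $0<\gamma<1$ and $0<\rho\le1$ there is $\delta=\delta(\gamma,\rho)>0$ with the following property. Assume that $\Psi_n^{1/\gamma}$ is a lattice exponent and that
\begin{equation}\label{eq:weak}
\mu|B_n'(\mu)|\le\delta\big(\lambda_n^{-1}+B_n(\mu)\big)\quad\text{for all }\mu\ge m^2 .
\end{equation}
Then
\begin{equation}\label{eq:landau}
\Big|\frac1{g_n}-\frac1{\lambda_n}-\frac32B_n(m^2)\Big|\le\rho B_n(m^2).
\end{equation}
If these assumptions hold for all large $n$ and $B=\infty$, then every continuum limit is a nonzero Gaussian field.
\end{theorem}

The first assumption says that the random walk is obtained from another one by a $\gamma$-stable subordinator. Formula \eqref{eq:landau} is Landau's one-loop formula, see \cite{FFS}. Condition \eqref{eq:weak} is a weak coupling condition: the coupling predicted by this formula at the scale $\mu$ should vary slowly with $\log\mu$. For the weakly coupled nearest-neighbor model on $\ZZ^4$, the logarithmic decay of the coupling is known from the renormalization group \cite{BBS,GK,HT}.

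Together, the two theorems determine the threshold at the critical order. Let $d\le3$ and $a\ge0$, choose $0<\vartheta\le1$ with $a\vartheta<1-d/4$, and set
$$
F(u)=u^{d/4}\log^a(e+u^\vartheta),\qquad \Psi(p)=F(|p|^2),\qquad \Psi_n=F(\Delta_{\eps_n}).
$$
Then $X$ is a subordinate Brownian motion, and it has double points if and only if $a>1/2$.

\begin{corollary}\label{cor}
For this family the following holds.
\begin{itemize}
\item If $a>1/2$, then for every constant $\lambda_n=\lambda>0$ and all large $m$, every continuum limit is non-Gaussian.
\item If $a\le1/2$, there is $c>0$ such that for every $m>0$ and every sequence $\lambda_n\le c|\log\eps_n|^{2a}$, every continuum limit is Gaussian. If moreover $\lambda_n=o(|\log\eps_n|^{2a})$, then $g_n\sim\lambda_n/(1+\frac32\lambda_nB_n(m^2))$.
\end{itemize}
\end{corollary}

For $a>0$ the second statement includes all bounded sequences $\lambda_n$. The case $a=0$ is of the type treated in \cite{Pa}, where triviality is proved at all couplings but without the asymptotics of $g_n$. To our knowledge, neither existence nor triviality was known for any $a>0$.

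Some questions remain. We prove triviality only under the two assumptions of Theorem~\ref{th:triv}, so strong bare coupling and general exponents are not covered. We also do not prove that the continuum limit in Theorem~\ref{th:exist} is unique.

Section~\ref{sec2} collects the correlation inequalities that we use. Theorem~\ref{th:exist} is proved in Section~\ref{sec3} by a lace expansion. Theorem~\ref{th:triv} and Corollary~\ref{cor} are proved in Section~\ref{sec4} by differential inequalities for the cumulants.

\section{Preliminaries}\label{sec2}

When we work on a single torus $\Lambda$, we drop the index $n$ and replace $\phi$ by $\eps^{d/2}\phi$. This removes the factor $\eps^d$ from \eqref{eq:measure}, multiplies $\lambda$ and $g$ by $\eps^{-d}$, and leaves $\Psi$, $\nu$ and $m$ unchanged. We write $\int_p=|\Lambda|^{-1}\sum_{p\in\Lambda^*}$ and, in these units, $B(\mu)=\int_p(\mu+\Psi)^{-2}=\eps^dB_n(\mu)$. Thus $\lambda B$, \eqref{eq:weak} and \eqref{eq:landau} are not affected. Let $U_j(x_1,\dots,x_j)$ be the joint cumulants of the field, and put
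$$
S(x)=\la\phi_0\phi_x\ra,\qquad \hat S(p)=\sum_xS(x)\cos p\cdot x,\qquad\chi=\hat S(0).
$$

The following facts hold for every $\phi^4$ measure on a finite set with ferromagnetic pair interaction, quartic term $\frac\lambda{24}\sum_x\phi_x^4$, arbitrary coefficients of the terms $\phi_x^2$, and no external field. Facts (I1)--(I3) pass from Ising models to $\phi^4$ models by the approximation of \cite{SG}.

\begin{itemize}
\item[(I1)] (Griffiths, see \cite{GJ}.) Monomials in $\phi$ have nonnegative means and covariances.
\item[(I2)] (Shlosman \cite{Sh}.) $(-1)^{j-1}U_{2j}\ge0$ for all $j\ge1$, also at coinciding points. For $j=2$ this is the Lebowitz inequality.
\item[(I3)] (Newman \cite{N}.) For $f\ge0$ we have $\la e^{t\phi(f)}\ra=e^{q t^2}\prod_j(1+q_jt^2)$ with $q,q_j\ge0$ and $\sum q_j<\infty$. Hence, for real $t$,
$$
\tfrac12c_2(f)t^2+\tfrac1{24}c_4(f)t^4\le\log\la e^{t\phi(f)}\ra\le\tfrac12c_2(f)t^2 .
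$$
\item[(I4)] (The skeleton inequalities \cite{BFS1}.) With $S_{xy}=\la\phi_x\phi_y\ra$,
$$
0\le U_4(x_1,\dots,x_4)+\lambda\sum_y\prod_{i=1}^4S_{x_iy}\le\frac{\lambda^2}2\sum\sum_{y,z}S_{x_iy}S_{x_jy}S_{yz}^2S_{zx_k}S_{zx_l},
$$
where the first sum on the right runs over the three pairings $\{i,j\},\{k,l\}$.
\end{itemize}

By (I1), $\chi$ is a decreasing analytic function of $\nu$. It tends to $0$ as $\nu\to\infty$, and $\chi\ge\la\phi_0^2\ra\to\infty$ as $\nu\to-\infty$. So the counterterm is well defined.

\begin{lemma}\label{lem:disc}
Every symmetric L\'evy exponent has a discretization.
\end{lemma}

\begin{proof}
The compound Poisson exponents $j(1-e^{-\Psi/j})$ converge to $\Psi$ locally uniformly. Round each coordinate of their jumps toward zero to a multiple of $\eps$. A diagonal argument gives lattice exponents $\widetilde\Psi_\eps$ that converge to $\Psi$ locally uniformly as $\eps\to0$. If $B=\infty$, these form a discretization by Fatou's lemma.

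If $B<\infty$, then $d\le3$, since $\Psi(p)=O(|p|^2)$ at infinity. On $(-\pi/\eps,\pi/\eps]^d$ we have $\Delta_\eps(p)\ge4|p|^2/\pi^2$. For fixed $n$, dominated convergence shows that the integral of $(1+\widetilde\Psi_\eps+\Delta_\eps/n)^{-2}$ over this cube has a limit at most $(2\pi)^dB(1)$. Put $\Psi_n=\widetilde\Psi_{\eps_n}+\Delta_{\eps_n}/n$, choosing first $\eps_n$ small and then $L_n$ large so that $B_n(1)\le B(1)+1/n$. The sums over bounded sets of $p$ converge to the corresponding integrals. Hence the tails are uniformly small, and $B_n(\mu)\to B(\mu)$ for every $\mu$.
\end{proof}

\begin{lemma}\label{lem:tight}
The measures \eqref{eq:measure} are tight on $\mathcal S'(\RR^d)$. Every continuum limit is stationary, and its moments are the limits of the lattice moments.
\end{lemma}

\begin{proof}
Since $S\ge0$ and $\chi=m^{-2}$, we have $c_2(f)\le m^{-2}\eps_n^d\sum_xf(x)^2$. This is bounded by the square of a fixed Schwartz seminorm, which gives tightness. By (I3), applied to the positive and negative parts of $f$, the exponential moments of $\phi(f)$ are bounded in $n$, so the moments converge. Stationarity follows from the invariance under lattice translations and the bound on $c_2$.
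\end{proof}

The letter $C$ stands for a finite constant that may change from line to line. It is absolute in Section~\ref{sec3}. In Section~\ref{sec4} it depends only on $\gamma$, as do the constants in $O(\eta)$.

\section{Existence of non-Gaussian limits}\label{sec3}

In view of (I4), the main task is to estimate the two-point function uniformly in the lattice. Following \cite{BFS2}, we do this by a continuity argument. In place of the perturbative estimates of \cite{BFS2} we use the continuous-time lace expansion of Brydges, Helmuth and Holmes \cite{BHH}, which was developed for critical models in high dimensions (see also \cite{Sa}). We derive it here, because we need bounds that do not involve the divergent quantity $S(0)$. The use of trigonometric weights comes from \cite{BCHSS,HHS}. Put
$$
H(k)=\max_xS(x)(1-\cos k\cdot x).
$$

\begin{proposition}\label{prop:lace}
Assume $\lambda\|S\|_2^2\le1$. Then there is a symmetric function $\Pi$ on $\Lambda$ such that, for all $k\in\Lambda^*$,
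\begin{gather}
\hat S(k)^{-1}=\chi^{-1}+\Psi(k)+\sum_x\Pi(x)(1-\cos k\cdot x),\label{eq:dyson}\\
\sum_x|\Pi(x)|(1-\cos k\cdot x)\le17\lambda^2\|S\|_2^2\,H(k).\label{eq:Pi}
\end{gather}
\end{proposition}

\begin{proof}
For $\tau\in[0,\infty)^\Lambda$, replace $\phi_x^2$ by $\phi_x^2+2\tau_x$ in the potential $\frac\nu2\phi_x^2+\frac\lambda{24}\phi_x^4$. Denote the resulting expectation and partition function by $\la\cdot\ra_\tau$ and $Z(\tau)$, and let $W(\tau)=\log(Z(\tau)/Z(0))$. By (I1), $\la\phi_x\phi_y\ra_\tau\le S(y-x)$. We have
$$
\partial_x\partial_yW(\tau)=-\frac\lambda3\mathbf 1_{x=y}+\frac{\lambda^2}{36}\big(\la\phi_x^2\phi_y^2\ra_\tau-\la\phi_x^2\ra_\tau\la\phi_y^2\ra_\tau\big).
$$
Hence (I1) and (I2) give
\begin{equation}\label{eq:V}
|\partial_x\partial_yW(\tau)|\le V(y-x),\qquad V:=\frac\lambda3\mathbf 1_{\{0\}}+\frac{\lambda^2}{18}S^2,\qquad\|V\|_1\le\frac\lambda2 .
\end{equation}

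Let $\xi$ be the continuous-time random walk on $\Lambda$ with exponent $\Psi$, and let $\tau_{s,t}$ be its vector of occupation times during $[s,t]$. The random walk representation \cite{BFSp,BHH} states that
$$
\la\phi_x\phi_y\ra_\tau=\int_0^\infty\EE_x\big[e^{W(\tau+\tau_{0,T})-W(\tau)};\ \xi_T=y\big]\,dT .
$$
Put $Y(s,t)=e^{W(\tau_{s,t})}$ and $R(a,b,c)=Y(a,c)/Y(a,b)$ for $a\le b\le c$. By the Markov property,
\begin{equation}\label{eq:line}
\int_b^\infty\EE\big[R(a,b,c);\ \xi_c=y\ \big|\ \xi_s,\,s\le b\big]\,dc\le S(y-\xi_b),
\end{equation}
with equality if $a=b$. Note that $W(\tau)\le-\sum_x(\nu\tau_x+\lambda\tau_x^2/6)$. So all time integrals below converge absolutely.

Let $r(s,t)=(\partial_{\xi_s}\partial_{\xi_t}W)(\tau_{s,t})$ and $\nu_*=-\partial_xW(0)$, which does not depend on $x$. Differentiation in the two endpoints gives
\begin{equation}\label{eq:logY}
\log Y(a,b)=-\nu_*(b-a)+\iint_{a<s<t<b}r(s,t)\,ds\,dt .
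\end{equation}
Integrating the derivative of $s\mapsto e^{-s}Y(s,T)$, we get
$$
Y(0,T)=e^{-T}+\int_0^Te^{-s}Y(s,T)\Big(1-\nu_*+\int_s^Tr(s,t)\,dt\Big)ds .
$$
We take the expectation on $\{\xi_T=y\}$, integrate over $T$, and use the Markov property at time $s$. After a Fourier transform this yields $(1+\Psi)\hat S=1+(1-\nu_*)\hat S+\hat M_1$, that is,
\begin{equation}\label{eq:SD}
(\Psi+\nu_*)\hat S=1+\hat M_1,\quad M_1(y)=\iint_{0<t<T}\EE_0[r(0,t)Y(0,T);\ \xi_T=y]\,dt\,dT .
\end{equation}
By \eqref{eq:logY}, $R(a,b,c)=Y(b,c)\exp\int_a^b\int_b^cr(s,t)\,dt\,ds$. Differentiating the exponential in $c$, we obtain
\begin{equation}\label{eq:rec}
R(a,b,T)=Y(b,T)+\int_b^T\!\!\int_a^br(s,c)R(a,b,c)R(b,c,T)\,ds\,dc .
\end{equation}
With $t_{-1}=t_0=s_1=0$, define
$$
\Pi_N(y)=\int\EE_0\Big[\prod_{i=1}^Nr(s_i,t_i)R(t_{i-2},t_{i-1},t_i);\ \xi_{t_N}=y\Big],
$$
where the integral is over the $2N-1$ times
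$$
0<s_2<t_1<s_3<t_2<\dots<s_N<t_{N-1}<t_N .
$$
Define $M_N(y)$ in the same way, with an additional factor $R(t_{N-1},t_N,T)$, an additional integral over $T>t_N$, and the event $\{\xi_T=y\}$. This agrees with \eqref{eq:SD} for $N=1$, and \eqref{eq:rec} gives
\begin{equation}\label{eq:MN}
M_N=\Pi_N*S+M_{N+1}.
\end{equation}

To estimate $\Pi_N$, we fix the positions $x_i=\xi_{s_i}$ and $y_i=\xi_{t_i}$, use \eqref{eq:V}, and write
$$
R(t_{i-2},t_{i-1},t_i)=R(t_{i-2},t_{i-1},s_{i+1})R(t_{i-2},s_{i+1},t_i),\qquad i<N.
$$
We then integrate the times by \eqref{eq:line}, starting with the last one. It follows that $|\Pi_N(y)|$ is at most the sum, over all positions with $y_N=y$, of $\prod_iV(y_i-x_i)$ times one factor $S$ for each of the $2N-1$ increments of the sequence
\begin{equation}\label{eq:seq}
0=x_1,\ x_2,\ y_1,\ x_3,\ y_2,\ \dots,\ x_N,\ y_{N-1},\ y_N .
\end{equation}
The same bound, convolved with $S$, holds for $|M_N|$.

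We claim that if any one factor $S$ is deleted and $y$ is also summed, the result is at most $\|V\|_1^N\|S\|_2^{2N-2}$. This is clear for $N=1$. For $N\ge2$, fix the differences $y_i-x_i$. Each factor $S$ is then a translate of $S$ evaluated at some $x_i-x_j$, and we view it as an edge $\{i,j\}$. The even increments in \eqref{eq:seq} give the path $1,2,\dots,N$. The odd increments give the edges $\{1,2\}$, $\{i,i+2\}$ for $1\le i\le N-2$, and $\{N-1,N\}$, which form a cycle through all $N$ vertices. If the deleted edge lies on the cycle, two spanning trees remain. If it lies on the path, some edge of the cycle joins the two pieces of the path. Moving that edge from the cycle to the path again leaves two spanning trees. For each tree, the sum over $x_2,\dots,x_N$ of the squared product equals $\|S\|_2^{2N-2}$. The claim now follows from the Cauchy--Schwarz inequality and summation over the differences $y_i-x_i$.

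Since $\|V\|_1\|S\|_2^2\le1/2$, the series $\Pi=\sum_N\Pi_N$ converges and $M_N\to0$. By \eqref{eq:SD} and \eqref{eq:MN}, $(\Psi+\nu_*-\hat\Pi)\hat S=1$. Thus $\Pi$ is symmetric and \eqref{eq:dyson} holds. Finally, we apply the inequality $1-\cos\sum_{j=1}^q\theta_j\le q\sum_{j=1}^q(1-\cos\theta_j)$ to the increments of \eqref{eq:seq}, and bound the weighted factor $S$ by $H(k)$. The claim gives
$$
\sum_y|\Pi_N(y)|(1-\cos k\cdot y)\le(2N-1)^22^{-N}\lambda^2\|S\|_2^2H(k),\qquad N\ge2 .
$$
For $N=1$ we have $|\Pi_1|\le VS$. The weight vanishes at the origin, so the corresponding sum is at most $\frac1{18}\lambda^2\|S\|_2^2H(k)$. As $\sum_{N\ge2}(2N-1)^22^{-N}=33/2$, this proves \eqref{eq:Pi}.
\end{proof}

\begin{proposition}\label{prop:two}
If $\chi=m^{-2}$ and $\kappa=\lambda B(m^2)\le1/60$, then $\|S\|_2^2\le2B(m^2)$ and
$$
|\hat S(k)^{-1}-m^2-\Psi(k)|\le340\kappa^2\Psi(k),\qquad k\in\Lambda^*.
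$$
\end{proposition}

\begin{proof}
Write $B=B(m^2)$, and let $\nu$ range over the half-line on which $\chi\le m^{-2}$. Suppose that, for some such $\nu$,
\begin{equation}\label{eq:boot}
\|S\|_2^2\le2B\qquad\text{and}\qquad H\le10B\Psi .
\end{equation}
Then \eqref{eq:Pi} is at most $340\kappa^2\Psi(k)\le\Psi(k)/10$. Let $J$ be the jump rates of the walk on $\Lambda$, and put $K=J+\Pi$, $E=1/\hat S$ and $Q(k)=\sum_x|K(x)|(1-\cos k\cdot x)$. By \eqref{eq:dyson},
$$
E\ge\tfrac9{10}(m^2+\Psi),\qquad Q\le\tfrac{11}{10}\Psi\le\tfrac54E,\qquad\|S\|_2^2=\int_pE^{-2}\le\tfrac54B .
$$
Write $E=E(p)$ and $E_\pm=E(p\pm k)=E+\alpha\pm\beta$, where
$$
\alpha=\sum_xK(x)\cos(p\cdot x)(1-\cos k\cdot x),\qquad\beta=\sum_xK(x)\sin(p\cdot x)\sin(k\cdot x).
$$
We have $|\alpha|\le Q(k)$, and $\beta^2\le4Q(p)Q(k)\le5EQ(k)$ by the Cauchy--Schwarz inequality. The Fourier transform of $S(x)(1-\cos k\cdot x)$ equals
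$$
\frac1E-\frac12\Big(\frac1{E_+}+\frac1{E_-}\Big)=\frac\alpha{2E}\Big(\frac1{E_+}+\frac1{E_-}\Big)-\frac{\beta^2}{EE_+E_-}.
$$
Integrating its absolute value over $p$, we get $H(k)\le6Q(k)\|S\|_2^2\le9B\Psi(k)$.

Thus \eqref{eq:boot} implies the same bounds with the constants $5/4$ and $9$. If $\Psi(k)=0$, then $H(k)=0$ for every $\nu$, because $S$ is supported on the subgroup generated by the jumps. Since $S$ is continuous in $\nu$ and tends to $0$ as $\nu\to\infty$, we conclude that \eqref{eq:boot} holds on the whole half-line. The proposition follows from \eqref{eq:dyson} and \eqref{eq:Pi} at its endpoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}]
Take $\kappa_0<1/60$, so that Proposition~\ref{prop:two} applies for large $n$. It gives \eqref{eq:c2} on the lattice. Regard $S$ and $G$ as convolution operators there. Their kernels are nonnegative with total mass $m^{-2}$. Hence $S-G$ has norm at most $2m^{-2}$ on $\ell^\infty$, and it has norm at most $C\kappa^2m^{-2}$ on $\ell^2$. By interpolation its norm on $\ell^4$ is at most $C\kappa m^{-2}$, so that
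$$
\big|\|Sf\|_4^4-\|Gf\|_4^4\big|\le C\kappa m^{-8}\|f\|_4^4 .
$$
By (I4) and Young's inequality,
$$
\big|c_4(f)+\lambda\|Sf\|_4^4\big|\le\tfrac32\lambda^2\|S\|_2^2\,\big\|S|f|\big\|_4^4\le3\kappa\lambda m^{-8}\|f\|_4^4 .
$$
This proves \eqref{eq:c4} on the lattice. Both estimates keep their form in the original units.

For $f\in C_c^\infty$, the discrete Fourier transforms of $f$ converge locally uniformly, and they decay faster than any power on $\Lambda_n^*$, uniformly in $n$. Therefore the lattice versions of $(f,Gf)$ and $\|Gf\|_4^4$ converge to the continuum ones. Lemma~\ref{lem:tight} now gives \eqref{eq:c2}, \eqref{eq:c4} and stationarity.

Finally, let $f_R=f(\cdot/R)$ with $f\ne0$. The operator $m^2G$ is convolution with a probability measure, so $\|m^2Gf_R\|_4/\|f_R\|_4\to1$ as $R\to\infty$. If $C\kappa_0<1$, then \eqref{eq:c4} shows that $c_4(f_R)<0$ for large $R$. Hence the limit is not Gaussian.
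\end{proof}

\section{Landau's formula and triviality}\label{sec4}

We now turn to Theorem~\ref{th:triv}. Here $\lambda B$ may be large, and the expansion of Section~\ref{sec3} is not available. Instead we remove the long jumps of the walk and restore them gradually. Differential equations in such a cutoff were used for long-range percolation by Hutchcroft \cite{H}. For the cumulants they form an infinite hierarchy of Polchinski's type \cite{Po}, which we truncate by means of (I2).

Put $\beta=1/\gamma>1$ and, for $\mu>0$,
$$
h_\mu(p)=\exp\Big\{-\Big(\frac{\Psi(p)}{\Gamma(1-\gamma)\mu}\Big)^\beta\Big\},\qquad K_\mu(p)=\int_\mu^\infty(1-h_s(p))\,ds .
$$
Since $\Psi^\beta$ is a lattice exponent, $h_\mu$ is the characteristic function of a symmetric probability $\check h_\mu$ on $\Lambda$. Hence $K_\mu$ is a lattice exponent. Direct integration gives $K_0=\Psi$, and
\begin{equation}\label{eq:theta}
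1-h_\mu\le\theta,\qquad K_\mu\le\frac{\mu\theta}{\beta-1},\qquad\text{where }\ \theta:=(\Psi/\mu)^\beta .
\end{equation}
We consider the ferromagnetic measures in which $\nu+\Psi$ is replaced by $\nu+\mu+K_\mu$. The original measure corresponds to $\mu=0$. All quantities below depend on $\mu$, and we write $D=-d/d\mu$.

For even $j$, define the real numbers
$$
a_j(k)=\sum_{x_2,\dots,x_j}|U_j(0,x_2,\dots,x_j)|\cos k\cdot x_2 .
$$
A bar will denote the value at $k=0$. Thus $|a_j|\le\bar a_j$, $a_2=\hat S$ and $\bar a_2=\chi$. Put $b=\bar a_4$ and $g=b/\chi^4$. By (I4), $g\le\lambda$. Also $b>0$, for otherwise (I3) would make $\sum_x\phi_x$ Gaussian, which its tails exclude.

The derivative of $\mu+K_\mu$ is $h_\mu$. So the logarithm $\mathcal F$ of the partition function, as a function of an external field, satisfies
$$
D\mathcal F=\frac12\sum_{x,y}\check h_\mu(x-y)\big(\partial_x\partial_y\mathcal F+\partial_x\mathcal F\,\partial_y\mathcal F\big).
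$$
We differentiate $j$ times at zero field. The product gives one term for each partition of the $j$ points into two sets of odd size. By (I2), these terms have the sign of $U_j$, whereas the term containing $U_{j+2}$ has the opposite sign. With $h=h_\mu(k)$, we obtain
\begin{equation}\label{eq:flow}
\begin{split}
Da_2&=ha_2^2-l_2,\\
Da_4&=2(ha_2+\chi)a_4-l_4,\\
Da_6&=(2ha_2+4\chi)a_6+4ba_4+6ha_4^2-l_6,\\
D\bar a_8&\le8\chi\bar a_8+56b\bar a_6 .
\end{split}
\end{equation}
In the third line, four of the ten partitions into triples keep the first two points together, and six separate them. Each $l_j$ is the Fourier transform of a nonnegative function, and
$$
|l_j(k)|\le\bar l_j=\frac12\int_ph\,a_{j+2}.
$$
The relative size of these terms is measured by
$$
\omega(\mu)=g\chi^2\int_ph_\mu .
$$

\begin{proposition}\label{prop:flow}
There is $\eta=\eta(\gamma,\rho)\in(0,1/2)$ with the following property. Assume that $\chi=m^{-2}$ at $\mu=0$, and that $\omega(\mu)\le\eta$ for all $\mu>0$. Then \eqref{eq:landau} holds at $\mu=0$, and for all $\mu\ge0$,
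\begin{equation}\label{eq:concl}
1-\eta\le\frac{1}{(m^2+\mu)\chi}\le1,\qquad\frac1g\ge\frac1\lambda+B(m^2+\mu).
\end{equation}
Moreover, $a_2\ge(1-C\theta)\chi$ for all $\mu>0$.
\end{proposition}

\begin{proof}
We introduce the ratios
$$
u=\frac{a_2}\chi,\quad v=\frac{a_4}b,\quad z=\frac{a_6\chi}{b^2},\quad\zeta=\frac{\bar a_8\chi^2}{b^3},\quad r_2=\frac{l_2}{\chi^2},\quad r_4=\frac{l_4}{\chi b},\quad r_6=\frac{l_6}{b^2}.
$$
Then $0\le u\le1$, $|v|\le1$, $|z|\le\bar z$, $|r_j|\le\bar r_j$, and
\begin{equation}\label{eq:r}
\bar r_2=\frac{g\chi^2}2\int_phv\le\frac\eta2,\qquad\bar r_4=\frac{g\chi^2}2\int_phz\le\frac{\eta\bar z}2,\qquad\bar r_6\le\frac{\eta\zeta}2 .
\end{equation}
Since $d\chi^{-1}/d\mu=1-\bar r_2$, the first part of \eqref{eq:concl} follows. We use the time $\sigma=-\int_0^\mu\chi$, which runs over $(-\infty,0]$, and denote $d/d\sigma=\chi^{-1}D$ by a prime. Then $\chi'=(1-\bar r_2)\chi$ and $b'=(4-\bar r_4)b$, and \eqref{eq:flow} becomes
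\begin{equation}\label{eq:ode}
\begin{split}
u'&=(hu-1)u+\bar r_2u-r_2,\\
v'&=2(hu-1)v+\bar r_4v-r_4,\\
z'&=(2hu-3)z+4v+6hv^2+(2\bar r_4-\bar r_2)z-r_6,\\
\zeta'&\le(3\bar r_4-2)\zeta+56\bar z .
\end{split}
\end{equation}
Also $g'=(4\bar r_2-\bar r_4)g$. With $w=z-4v$, this and \eqref{eq:r} give the identity
\begin{equation}\label{eq:g}
D\Big(\frac1g\Big)=\frac12\chi^3\int_phw .
\end{equation}
Our aim is to compute $w$ up to a small error.

Consider first the limit $\mu\to\infty$ on the fixed torus. The law of $(\nu+\mu)^{1/2}\phi$ is a standard Gaussian measure perturbed by the quartic coupling $\tilde\lambda=\lambda(\nu+\mu)^{-2}$ and the quadratic form $\widetilde K=K_\mu/(\nu+\mu)=O(\mu^{-\beta})$. By Wick's formula, its cumulant of order $2j$ is $\tilde\lambda^{j-1}$ times a smooth function of $\tilde\lambda\ge0$ and $\widetilde K$. At the origin this function is given by the trees with $2j$ labeled leaves and inner vertices of degree four. For $2j=4,6,8$ there are $1$, $10$ and $280$ such trees. Also, $u=v=1$ whenever $\widetilde K=0$, since the sites are then independent. Hence, as $\mu\to\infty$,
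\begin{equation}\label{eq:init}
g\to\lambda,\qquad\bar z\to10,\qquad\zeta\to280,\qquad \mu^\beta(1-u)\text{ and }\mu^\beta(1-v)\text{ stay bounded}.
\end{equation}
We do not need any uniformity in \eqref{eq:init}.

At $k=0$, \eqref{eq:r} and \eqref{eq:ode} give $\bar z'\le-\bar z+10+\eta\bar z^2$. For $\eta<1/121$ the right-hand side is negative at $\bar z=11$, so $\bar z\le11$ at all times. Then $\zeta'\le(17\eta-2)\zeta+616$, so $\zeta\le400$ at all times. Consequently all the $r_j$ are $O(\eta)$, and $\bar r_4\le6\eta$.

Next we fix $k$, put $\psi=\Psi(k)$, and show that
\begin{equation}\label{eq:spread}
1-u\le C\theta,\qquad1-v\le C\theta .
\end{equation}
If $\psi=0$, then $K_\mu(k)=0$, so $\cos k\cdot x=1$ on the subgroup generated by the jumps and $u=v=1$. Let $\psi>0$. Using $r_j\le\bar r_j$ and $1-hu\le\theta+(1-u)$, we get
$$
(1-u)'\le\theta+(1+\eta)(1-u),\qquad(1-v)'\le2\theta+2(1-u)+6\eta(1-v).
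$$
On the other hand, $\theta'=\beta\theta/(\mu\chi)\ge\beta(1-\eta)\theta$. For small $\eta$, the function $y=(1-u)/\theta$ therefore satisfies $y'\le1-\frac12(\beta-1)y$. It is bounded near $\sigma=-\infty$ by \eqref{eq:init}, so $y\le2/(\beta-1)$. The same argument then applies to $(1-v)/\theta$. This proves \eqref{eq:spread} and the last assertion of the proposition.

We now compare with the free covariance $G_\mu=(m^2+\mu+K_\mu)^{-1}$, which solves $DG_\mu=hG_\mu^2$. Let $u_0=(m^2+\mu)G_\mu(k)\in(0,1]$. By \eqref{eq:theta} and the first part of \eqref{eq:concl}, we have $1-u_0\le C\theta$ and $u_0'=(hu_0-1)u_0+O(\eta)$. By \eqref{eq:ode},
$$
w'=(2hu-3)w+6hv^2+O(\eta).
$$
So the differences $e_1=u-u_0$, $e_2=v-u^2$ and $e_3=w-6u^3$ satisfy
\begin{align*}
e_1'&=(hu+hu_0-1)e_1+O(\eta),\\
e_2'&=2(hu-1)e_2+O(\eta),\\
e_3'&=(2hu-3)e_3+6h(v+u^2)e_2+O(\eta).
\end{align*}
The leading coefficients in these three equations are at most $1$, $0$ and $-1$, respectively.

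Let $0<\alpha<1<R$ and $\beta_1=(1+\beta)/2$. For $\mu\ge R\psi$, \eqref{eq:spread} gives $|e_1|+|e_2|\le CR^{-\beta}$. For small $\eta$ we have $\chi\le\beta_1/\mu$, so the range $\alpha\psi\le\mu\le R\psi$ takes time at most $\beta_1\log(R/\alpha)$. Gronwall's inequality yields
$$
|e_1|+|e_2|\le C(R^{-\beta}+\eta)(R/\alpha)^{\beta_1}\qquad\text{for }\mu\ge\alpha\psi .
$$
Since $\beta_1<\beta$, we can choose first $R$ and then $\eta\le\alpha$, depending only on $\gamma$ and $\alpha$, so that the right-hand side is at most $\alpha$. The function $e_3$ is bounded, so its equation gives $|e_3|\le C\alpha$ in the same range. Thus $|w-6u_0^3|\le C\alpha$ for $\mu\ge\alpha\psi$. For $\mu<\alpha\psi$ we use instead that $\sqrt h\le C\alpha$ and $|w|\le15$. In both cases,
$$
|\chi^3hw-6hG_\mu^3|\le C\alpha\sqrt h\,(m^2+\mu)^{-3}.
$$
Furthermore, $\int_\mu^\infty h_sG_s^3\,ds=\frac12G_\mu^2$ and
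$$
\int_\mu^\infty\frac{\sqrt{h_s}}{(m^2+s)^3}\,ds\le C\min\{(m^2+\mu)^{-2},\psi^{-2}\}\le\frac C{(m^2+\mu+\psi)^2}.
$$
Integrating \eqref{eq:g} from $\mu$ to $\infty$, we arrive at
$$
\Big|\frac1g-\frac1\lambda-\frac32\int_pG_\mu^2\Big|\le C\alpha B(m^2+\mu).
$$
We choose $\alpha$ so that $C\alpha\le\rho/2$. Since $G_\mu\ge(m^2+\mu+\Psi)^{-1}$, with equality at $\mu=0$, this gives \eqref{eq:landau} and the second part of \eqref{eq:concl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:triv}]
We verify the hypothesis of Proposition~\ref{prop:flow} by continuity. Replace the counterterm $\nu$ by $\tilde\nu\ge\nu$, and let $\Omega(\tilde\nu)=\sup_{\mu>0}\omega(\mu)$. By (I1), $\chi$ decreases in both $\tilde\nu$ and $\mu$, and it tends to $0$ when either of them tends to infinity. Hence $g\chi^2\le\lambda\chi^2$ is a continuous function of $(\tilde\nu,\mu)\in[\nu,\infty)\times[0,\infty)$ that vanishes at infinity. Since $0\le\int_ph_\mu\le1$, the function $\Omega$ is continuous and tends to $0$.

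Suppose that $\Omega(\tilde\nu)\le\eta$. The mass $\tilde m$ corresponding to $\tilde\nu$ is at least $m$. Put $M=\tilde m^2+\mu$, so that $h_\mu\le h_M\le C(1+\Psi/M)^{-3}$. By \eqref{eq:concl} with the mass $\tilde m$, and by \eqref{eq:weak},
$$
\omega(\mu)\le\frac{CM\int_p(M+\Psi)^{-3}}{\lambda^{-1}+B(M)}\le C\delta .
$$
Choose $\delta$ with $C\delta\le\eta/2$. Then $\Omega$ takes no value in $(\eta/2,\eta]$, and so $\Omega(\nu)\le\eta/2$. Proposition~\ref{prop:flow} gives \eqref{eq:landau}.

Assume now that $B=\infty$. Then $g_n\le2/B_n(m^2)\to0$. The inequality $|\prod_{i=1}^4f(x_i)|\le\frac14\sum_if(x_i)^4$ and (I2) give, in the original units,
$$
|c_4(f)|\le g_nm^{-8}\eps_n^d\sum_xf(x)^4\longrightarrow0 .
$$
By (I3), in any continuum limit $\phi(f)$ is Gaussian for all nonnegative $f\in C_c^\infty$. By multilinearity all cumulants of order greater than two vanish, so the field is Gaussian.

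It remains to check that the field is not zero. For $f\ge0$, (I1) shows that $c_2(f)$ is at least its value at $\mu=1$. There $a_2\ge0$, and Proposition~\ref{prop:flow} gives $a_2(k)\ge\frac12(m^2+1)^{-1}$ on a fixed neighborhood of the origin for all large $n$. Hence $\liminf_nc_2(f)>0$ whenever $f\ge0$ and $f\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\gamma=d/4+a\vartheta<1$. For $u$ in the upper half-plane we have $0\le\arg\log(e+u^\vartheta)\le\vartheta\arg u$, so $F^{1/\gamma}$ preserves the upper half-plane. By \cite[Theorem 6.2]{SSV}, $F^{1/\gamma}$ and $F$ are Bernstein functions. By subordination, $\Psi$ is a L\'evy exponent, and $\Psi_n$ and $\Psi_n^{1/\gamma}$ are lattice exponents. Concavity of $F$ gives $4\pi^{-2}\Psi\le\Psi_n\le\Psi$ on $\Lambda_n^*$. Since $\Psi$ is radially increasing, it follows that $\Psi_n$ is a discretization. Write $\Psi(p)=|p|^{d/2}\ell(|p|)$, where $\ell\ge1$ is nondecreasing and slowly varying. Then $B<\infty$ if and only if $\int_1^\infty\ell(r)^{-2}\,dr/r<\infty$, that is, $a>1/2$. So the first statement follows from Theorem~\ref{th:exist}.

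Let $a\le1/2$ and $\delta>0$. For $\mu\ge m^2$, define $P$ by $P^{d/2}\ell(P)=\mu$. Comparing sums with integrals, we find constants $c_1,C_1>0$ such that, for large $n$ and all $\mu\ge m^2$,
$$
\mu|B_n'(\mu)|\le\frac{C_1}{\ell(\min\{P,1/\eps_n\})^2},\qquad B_n(\mu)\ge\frac{c_1\log R}{\ell(RP)^2}\quad\text{if }2\le R\le\frac1{\eps_nP}.
$$
Fix $R\ge2$ with $\delta c_1\log R\ge4C_1$, and then $P_0$ such that $\ell(RP)\le2\ell(P)$ for $P\ge P_0$. We check \eqref{eq:weak} for large $n$ in three ranges.
\begin{itemize}
\item If $P\le P_0$, its left-hand side is at most $C_1$, while $B_n(\mu)\to\infty$ uniformly.
\item If $P_0\le P\le1/(R\eps_n)$, its left-hand side is at most $\delta B_n(\mu)$.
\item If $P\ge1/(R\eps_n)$, its left-hand side is at most $4C_1\ell(1/\eps_n)^{-2}$.
\end{itemize}
Thus \eqref{eq:weak} holds for large $n$ provided that $\lambda_n\le\delta\ell(1/\eps_n)^2/(4C_1)$. Since $\ell(1/\eps_n)\asymp|\log\eps_n|^a$, Theorem~\ref{th:triv} with $\rho=1$ shows that the limits are Gaussian. If $\lambda_n=o(|\log\eps_n|^{2a})$, the theorem applies with every $\rho$, which gives the asymptotics of $g_n$.
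\end{proof}

\begin{remark}
For constant $\lambda_n$ and $0<a\le1/2$, Corollary~\ref{cor} gives $g_n\sim2/(3B_n(m^2))$, whatever the value of the bare coupling. This is of order $|\log\eps_n|^{2a-1}$ for $a<1/2$, and of order $1/\log|\log\eps_n|$ at the threshold $a=1/2$.
\end{remark}

\end{document}
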